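\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\I{{\mathbf 1}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Random bottleneck matchings:\\ The constant in the Leighton--Shor theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The longest edge in an optimal bottleneck matching of $n$ random points in the plane, divided by $n^{-1/2}(\log n)^{3/4}$, is shown to converge almost surely. For every norm the limit is expressed by the lifetime of the unit ball under the affine curve shortening flow. The corresponding limit for up-right matchings is also found.
\end{abstract}

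\section{Introduction and statement of results}

Matchings of random points in the plane are governed by logarithmic corrections, because all length scales contribute to the cost. For the average edge length the order of magnitude was found by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}, and for the quadratic cost the exact constant is due to Ambrosio, Stra and Trevisan \cite{AST}. For the longest edge Leighton and Shor \cite{LS} obtained the order $n^{-1/2}(\log n)^{3/4}$, see also Shor and Yukich \cite{SY}. Their theorem leaves open whether the rescaled length has a limit. We prove that it does.

Let $D\subset\R^2$ be a convex body of area one, and let $X_1,Y_1,X_2,Y_2,\dots$ be independent uniform points in $D$. Fix a norm $\|\cdot\|$ with unit ball $K$. For two measures of equal mass, $W_\infty$ denotes the least $a$ such that some coupling is concentrated on $\{\|x-y\|\le a\}$. With $\lambda$ the Lebesgue measure, put
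$$
W_n=W_\infty\Big(\frac1n\sum_{i=1}^n\delta_{X_i},\,\lambda|_D\Big),
\qquad
M_n=\min_{\pi}\max_{i\le n}\|X_i-Y_{\pi(i)}\| ,
$$
where $\pi$ runs through all permutations. If $D$ is a square and $n$ is a square number, the bottleneck cost of matching $X_1,\dots,X_n$ to the regular grid, which is the quantity in \cite{LS}, equals $W_n+O(n^{-1/2})$.

Two numbers enter the limit. For the first, let $\beta_1,\beta_2,\dots$ be independent two-sided standard Brownian motions and set
$$
A_B=\sup\Big\{\sum_{i=1}^{B-1}\beta_i(u_i)-\frac12\sum_{i=1}^B(u_i-u_{i-1})^2:\ u_i\in\R,\ u_0=u_B=0\Big\}.
$$
Otto, Palmieri and Wagner \cite[Theorem 2]{OPW} show that there is a constant $\alpha\in(0,\infty)$ such that, as $B\to\infty$ through the powers of two,
\begin{equation}\label{eq:OPW}
\frac{A_B}{B\log B}\to\alpha\qquad\mbox{almost surely.}
\end{equation}

The second number is geometric. Assume that $K$ is smooth with positive curvature. The {\it affine curve shortening flow} moves the boundary of $K$ inwards with speed equal to the cube root of the curvature. In terms of the support function $h_t(\varphi)$ it reads
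\begin{equation}\label{eq:flow}
\partial_th_t=-(h_t+h_t'')^{-1/3}.
\end{equation}
By Sapiro and Tannenbaum \cite{ST} and Andrews \cite{And}, there is a unique smooth, positively curved solution on a finite interval $[0,\tau(K))$, and it shrinks to a point as $t\to\tau(K)$. We have $\tau(rK)=r^{4/3}\tau(K)$, and $\tau$ is monotone under inclusion by the comparison principle. Hence $\tau$ extends continuously to all unit balls. The Euclidean disc has $\tau=3/4$.

\begin{theorem}\label{th:main}
For every convex body $D$ of area one and every norm,
$$
\frac{\sqrt n\,W_n}{(\log n)^{3/4}}\to\Big(\frac{\alpha}{2\tau(K)}\Big)^{3/4},
\qquad
\frac{\sqrt n\,M_n}{(\log n)^{3/4}}\to\sqrt2\,\Big(\frac{\alpha}{2\tau(K)}\Big)^{3/4}
$$
almost surely and in mean.
\end{theorem}

Now let $D=[0,1]^2$. In an {\it up-right matching}, $X_i$ may be joined to $Y_j$ only if $X_i\le Y_j$ in both coordinates. Let $U_n$ be the least possible number of unmatched points $X_i$. This problem comes from the analysis of bin packing \cite{KLM}, and $U_n$ is known to be of order $\sqrt n(\log n)^{3/4}$ \cite{Shor,LS,RT}.

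\begin{theorem}\label{th:upright}
Almost surely and in mean,
$$
\frac{U_n}{\sqrt n\,(\log n)^{3/4}}\to2\Big(\frac{2\alpha}3\Big)^{3/4}.
$$
\end{theorem}

The closest earlier results concern Gaussian models. Otto and Palmieri \cite{OP} connect the constant of the Brownian problem with the matching problem, up to an approximation step. Cheng, Otto and Palmieri \cite{COP} study the largest ratio of enclosed white noise to Euclidean perimeter, with a cut-off at small scales, in a domain of size $L$. They prove that its mean divided by $(\log L)^{3/4}$ converges, and that the limit arises from the constant of the linearized problem by the map $\alpha\mapsto(4\alpha/3)^{3/4}$. Thus the form of the Euclidean constant in Theorem \ref{th:main} is due to them. We do not use their theorem. As far as we know, the limits for the matching problems themselves and the dependence on the norm are new.

Our probabilistic tool is Talagrand's convex distance \cite{Tal}, which Reitzner \cite{Rei} extended to point processes. He writes a point process as the projection of a product space in which deleted points are sent to an extra state, and obtains a distance whose weights are normalized in $L^2$ of a counting measure. In Section \ref{sec:dist} we use a distance of similar form for signed integrals. The weights will be the indicator of the region between a curve and its chord, so that fluctuations can be charged to the energy of the curve. In a domain of size $L$ this controls {\it all chords simultaneously}, provided that many more than $(\log L)^{2/3}$ scales are treated at once. On the other hand, over far fewer than $(\log L)^{3/4}$ scales a curve can be replaced by a nearly flat graph. We work between these two exponents, and each group of scales then performs one Euler step of (\ref{eq:flow}).

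Refining polygons scale by scale goes back to \cite{Shor,LS} and is also central in \cite{DW,OPW}. The affine flow is known to govern another problem on random points, namely convex hull peeling \cite{CS}.

\section{The convex distance for signed integrals}\label{sec:dist}

Talagrand's inequality \cite[Theorem 4.1.1]{Tal} states that for a vector $X$ with independent coordinates
$$
\P(X\in A)\,\P(d_T(X,A)>s)\le e^{-s^2/4},
\qquad
d_T(x,A)=\sup_{\|a\|_2\le1}\inf_{y\in A}\sum_ia_i\I(x_i\ne y_i).
$$
The distance in \cite{Rei} counts only the points which have to be removed from a configuration. For signed integrands added points matter as well, and therefore we apply Talagrand's inequality with the locations held fixed.

Let $\xi=\sum_{i=1}^k\delta_{x_i}$ with distinct $x_i$. Give $\prod_i\{x_i,\triangle\}$ the uniform distribution, and project it to counting measures by discarding the entries $\triangle$. The image $\eta$ is a thinning of $\xi$ with probability $1/2$, and $d_T$ becomes
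$$
d_\xi(\eta,A)=\sup_{\|a\|_{2,\xi}\le1}\ \inf_{\nu\in A}\int a\,d\big((\eta\backslash\nu)+(\nu\backslash\eta)\big),
$$
where $\|a\|_{2,\xi}^2=\int a^2d\xi$ and $A$ is a set of subconfigurations of $\xi$. Thus
\begin{equation}\label{eq:Tal}
\P(\eta\in A)\,\P(d_\xi(\eta,A)>s)\le e^{-s^2/4}.
\end{equation}
We pass to Poisson processes by conditioning on the union of two copies, a device taken from Panchenko \cite{Pan}.

\begin{theorem}\label{th:dist}
Let $\eta,\eta'$ be independent Poisson processes with the same diffuse intensity measure. Let $\cF$ be a countable family of bounded functions, each vanishing outside a set of finite measure, and let $p:\cF\to\R$. Put $F(\nu)=\sup_{f\in\cF}[\int f\,d\nu-p(f)]$. Then for $s>0$, with probability at least $1-2e^{-s^2/8}$,
$$
\int f\,d\eta-p(f)\le F(\eta')+s\|f\|_{2,\eta+\eta'}\qquad\mbox{for all }f\in\cF .
$$
\end{theorem}

\begin{proof}
By exhaustion we may assume that $\cF$ and the intensity measure are finite. Condition on $\xi=\eta+\eta'$. Then each of $\eta,\eta'$ is a thinning of $\xi$ as above. Let $q$ be the least number such that $A=\{\nu\le\xi:F(\nu)\le q\}$ has conditional probability at least $e^{-s^2/8}$. The event $F(\eta')<q$ has conditional probability at most $e^{-s^2/8}$, and by (\ref{eq:Tal}) so has the event $d_\xi(\eta,A)>s$. If neither occurs, then for each $f$ there is $\nu\in A$ with $\int|f|\,d|\eta-\nu|\le s\|f\|_{2,\xi}$. Since $\int f\,d\nu-p(f)\le q\le F(\eta')$, the claim follows.
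\end{proof}

\section{Polygonal paths}\label{sec:poly}

We assume $0\in D$ and use throughout the notation
$$
L=\sqrt n,\quad T=\log L,\quad\Lambda=T^{3/4},\quad B=2^{\lceil T^{7/10}\rceil},\quad b=\log B .
$$
Then $T^{2/3}=o(b)$ and $b=o(\Lambda)$. Moreover $B=L^{o(1)}$, while $B$ grows faster than every power of $T$. Put $D_L=LD$, $Q_0=[-LT,LT]^2$ and $Q=[-L^2,L^2]^2$. We always take $L$ large, and {\it whp} means with probability $1-O(L^{-10})$. The constants $c,C>0$ may depend on $D$, on the norm and, later, on a given flow. Further dependence is shown by an index.

Let $\eta_1,\eta_2$ be independent Poisson processes of unit intensity on $\R^2$. We treat the one-sample and the two-sample case together by setting
$$
(\mu_1,\mu_2,\sigma)=(\eta_1,\lambda,1)\ \mbox{ or }\ (\eta_1,\eta_2,\sqrt2),
\qquad\omega=(\mu_1-\mu_2)/\sigma .
$$
For $s$ a power of two, $\omega_s$ is obtained by averaging $\omega$ over each square of the grid $s\Z^2$.

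A {\it path} $\gamma$ is an oriented polygonal line, possibly with self-intersections, and $|\gamma|$ is its Euclidean length. Close it by its chord, let $w_\gamma$ be the clockwise winding number, and write
$$
\omega(\gamma)=\int w_\gamma\,d\omega .
$$
On the curve itself we define $w_\gamma(z)=\lim_{s\downarrow0}w_\gamma(z+(s,s^2))$. With this convention $\omega$ is additive: if $\gamma$ is cut into subpaths $\gamma_j$ and $\gamma'$ is the path formed by their chords, then
\begin{equation}\label{eq:add}
\omega(\gamma)=\omega(\gamma')+\sum_j\omega(\gamma_j).
\end{equation}

\begin{lemma}\label{le:basic}
Whp the following holds for all powers of two $s\in[\sqrt T,L^3]$. In (i) and (iii) an arbitrary part of the boundary of $S$ may be omitted.
\begin{enumerate}
\item[(i)] If $S$ is the intersection of $Q$ or $D_L$ with at most four closed half-planes, then $|\eta_i(S)-\lambda(S)|\le C(\sqrt{T\lambda(S)}+T)$ for $i=1,2$.
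\item[(ii)] If $k$ closed squares $P$ of the grid $s\Z^2$ have a connected union meeting $Q$, then $\sum_P|\omega(P)|\le Cs(k+\sqrt{kT})$.
\item[(iii)] If $S\subset Q$ is a triangle, then $|\omega(S)-\omega_s(S)|\le C\sqrt{Ts(s+\diam S)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|f|\le1$, Bernstein's inequality gives
$$
\Big|\int f\,d(\eta_i-\lambda)\Big|\le C\Big(x\int f^2d\lambda\Big)^{1/2}+Cx
$$
with probability at least $1-2e^{-x}$. In (ii) there are at most $L^CC^k$ choices of the squares and of a sign for each of them. So (ii) follows with $x=C(k+T)$. In particular the density of $\omega_s$ on $Q$ is at most $C\sqrt T/s$ in absolute value.

Choose $L^C$ half-planes such that, within $Q$, every half-plane is enclosed between two of them whose difference has area at most one, the inner one lying in its interior. Then each $S$ satisfies $S_-\subset S\subset S_+$, up to the boundaries of $Q$ and $D_L$. Here $\lambda(S_+\backslash S_-)\le4$, and the pair of convex sets $S_\pm$ comes from a fixed family of size $L^C$. Apply Bernstein's inequality with $x=CT$ to the indicators of $S_-$ and $S_+\backslash S_-$. This proves (i). For (iii) apply it also to $\I_{S_-}$ minus its averages over the grid squares. That function vanishes outside the squares meeting $\partial S_-$, whose total area is at most $Cs(s+\diam S)$.
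\end{proof}

The next estimate is not sharp. Its point is that for paths with at most $B^6$ edges the factor in front of the length is $O(b)=o(\Lambda)$.

\begin{lemma}\label{le:crude}
Whp every path $\gamma\subset Q$ with $m$ edges satisfies
$$
|\omega(\gamma)|\le C(\sqrt T+\log m)|\gamma|+CmT .
$$
\end{lemma}

\begin{proof}
Let $\ell$ be the least power of two with $\ell\ge\max(\sqrt T,|\gamma|/m^2)$. Subdivide the closed polygon at its self-intersections and split it into simple cycles and edges traversed back and forth. This writes $w_\gamma$, almost everywhere, as a signed sum of indicators of Jordan domains of total perimeter at most $2|\gamma|$.

Let $U$ be one of these domains, with perimeter $p$. For $\ell\le s\le\diam U$, only the squares of side $2s$ meeting $\partial U$ contribute to $\omega_s(U)-\omega_{2s}(U)$. They consist of at most $Cp/s$ squares of side $s$. By Lemma \ref{le:basic}(ii) the difference is at most $C(p+\sqrt{psT})$ in absolute value. For $s\ge\diam U$ the bound on the density gives $|\omega_s(U)|\le Cp\sqrt T$. Summation over $s$ and $U$ yields
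$$
|\omega_\ell(\gamma)|\le C(\sqrt T+\log m)|\gamma| .
$$

It remains to estimate $\omega(\gamma)-\omega_\ell(\gamma)$. If $|\gamma|/m^2\ge\sqrt T$, write $w_\gamma$ as a signed sum over a fan of at most $m$ triangles. Lemma \ref{le:basic}(iii) gives the bound $Cm\sqrt{T\ell|\gamma|}\le C\sqrt T|\gamma|$. Otherwise $\ell\le2\sqrt T$, and each square of side $\ell$ carries $|\omega|$-mass at most $CT$. The oscillation of $w_\gamma$ on a square is at most the number of edges meeting it, the chord included. An edge $z$ meets at most $C(1+|z|/\ell)$ squares. This gives the bound $C(\sqrt T|\gamma|+mT)$.
\end{proof}

Given $x\ne y$, put $R=|y-x|$ and use positively oriented orthonormal coordinates in which $x=(0,0)$ and $y=(R,0)$. A {\it graph over} $[x,y]$ is the graph of a continuous piecewise linear function $v$ on $[0,R]$ with $v(0)=v(R)=0$. We denote the path by $v$ as well. Its energy is $\cE(v)=\frac12\int_0^R(v')^2$. Its length is at most $R+\cE(v)$, and
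\begin{equation}\label{eq:sup}
\|v\|_\infty\le\int_0^R|v'|\le\sqrt{2R\,\cE(v)} .
\end{equation}
A rising sun argument turns nearly straight paths into flat graphs.

\begin{lemma}\label{le:flat}
Let $0<\delta<1/2$. Whp the following holds. If $\gamma\subset Q$ is a path from $x$ to $y$ with at most $B$ edges and $|\gamma|<(1+\delta^2)R$, then replacing some disjoint subpaths by their chords produces a graph $v$ over $[x,y]$ with at most $3B$ edges, $|v'|\le2\delta$, and
$$
|\omega(\gamma)-\omega(v)|\le C\delta^{-2}b\,(|\gamma|-R)+CBT .
$$
\end{lemma}

\begin{proof}
Parametrize $\gamma$ by arc length, let $\gamma^1(s)$ be its first coordinate, and put $\psi(s)=(1+\delta^2)\gamma^1(s)-s$. Then $\psi(0)=0<\psi(|\gamma|)$. Let $s^*$ be the first time at which $\psi$ reaches $\psi(|\gamma|)$. Consider the interval $(s^*,|\gamma|)$ and the components of $\{s<s^*:\psi(s)<\max_{[0,s]}\psi\}$. Each component contains a vertex, so there are at most $B$ intervals. Replace the corresponding subpaths by their chords.

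At both ends of such an interval $\psi$ has the same value, and outside the intervals $\psi'\ge0$. Hence every edge of the new path is at most $1+\delta^2$ times as long as its horizontal increment. So the new path is a graph with $|v'|\le2\delta$. On each interval the mean of the nonnegative function $1-(\gamma^1)'$ is $\delta^2/(1+\delta^2)$, while its total integral is $|\gamma|-R$. Thus the replaced subpaths have total length at most $2\delta^{-2}(|\gamma|-R)$. Together they have at most $3B$ edges, and so has $v$. Now use (\ref{eq:add}) and Lemma \ref{le:crude}.
\end{proof}

\section{Graphs over a chord}\label{sec:graphs}

Here we show that (\ref{eq:OPW}) describes the best graph over every long chord at once. Fix $x,y$ and put $\ell=R/B$. Let $u$ be a graph over $[x,y]$ with nodes $(i\ell,u_i)$, $0\le i\le B$. Its staircase approximation is described by
$$
f_u(z)=\sum_{i=1}^{B-1}\I\big((i-\tfrac12)\ell\le z_1<(i+\tfrac12)\ell\big)\,
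\big[\I(0<z_2\le u_i)-\I(u_i<z_2\le0)\big].
$$
For $\kappa>0$ define
$$
Z(\kappa)=\sup_u\Big[\int f_u\,d\omega-\kappa\,\cE(u)\Big],\qquad Y=bR\kappa^{-1/3}.
$$
By right continuity it suffices to take rational $u_i$. In this section $R\ge B^4/2$ and $T^{0.6}\le\kappa\le T$, and all $o$-terms are uniform in this range. In particular $BT$ and $\sqrt{TBR}$ are $o(Y)$. For fixed $\delta>0$ and all $\cE\ge0$, Young's inequality and $T^{2/3}=o(b)$ give
\begin{equation}\label{eq:Young}
CT^{1/2}R^{3/4}\cE^{1/4}\le\delta\kappa\cE+C_\delta T^{2/3}R\kappa^{-1/3}=\delta\kappa\cE+o(Y).
\end{equation}

\begin{lemma}\label{le:Z}
Let $\eps>0$. Whp $|Z(\kappa)-\alpha Y|\le\eps Y$ for all $x,y\in\Z^2\cap2Q_0$ with $R\ge B^4/2$ and all $\kappa\in[T^{0.65},T^{0.9}]$.
\end{lemma}

\begin{proof}
We first show that $Z(\kappa)/Y\to\alpha$ in probability, uniformly in $R$ and $\kappa$. We have $\int f_u\,d\omega=\sum_iN_i(\ell u_i)$ with independent two-sided processes $N_i$. Each is a compensated Poisson process of rate one, or the difference of two such processes divided by $\sqrt2$. By the Koml\'os--Major--Tusn\'ady theorem in the form of \cite[Lemma 3.1]{Kur}, a compensated Poisson process $N$ can be coupled with a Brownian motion $\beta$ so that $\sup_{t\ge0}|N(t)-\beta(t)|/\log\max(2,t)$ has an exponential moment. Hence we may assume
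$$
|N_i(t)-\beta_i(t)|\le V_i(1+|t|^{1/3}),\qquad\E V_i\le C,
$$
with independent $\beta_i$. With probability tending to one $\sum V_i\le BT$. Then by (\ref{eq:sup}), for every $u$,
\begin{align*}
\sum_i|N_i(\ell u_i)-\beta_i(\ell u_i)|&\le BT\big(1+2R^{1/2}\cE(u)^{1/6}\big)\\
&\le\cE(u)+C(BT)^{6/5}R^{3/5}=\cE(u)+o(Y).
\end{align*}
Let $\widetilde Z$ be defined like $Z$ with $\beta_i$ in place of $N_i$. We have shown that
$$
\widetilde Z(\kappa+1)-o(Y)\le Z(\kappa)\le\widetilde Z(\kappa-1)+o(Y).
$$
Measuring the $u_i$ in units of $\ell\kappa^{-2/3}$ shows that $\widetilde Z(\kappa)$ is distributed as $\ell\kappa^{-1/3}A_B$. So the convergence follows from (\ref{eq:OPW}).

Next we use the convex distance to make the exceptional probability small. Regard $(\eta_1,\eta_2)$ as one Poisson process $\eta$ on two copies of the plane. Up to a deterministic term, $\int f_u\,d\omega$ is the integral with respect to $\eta$ of a function $\tilde f_u$ bounded by $|f_u|$ on each copy. Let $\eta'$ be an independent copy of $\eta$, and let $Z'$ be the corresponding copy of $Z$.

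Consider the $2(B-1)$ half-columns above and below the chord. In each of them, the number $P(t)$ of points of $\eta+\eta'$ in the initial part of area $t$ is a Poisson process of rate $4$. Since $e^{P(t)-8t}$ is a supermartingale, $P(t)\le8t+60T$ for all $t$ and all half-columns, except with probability $2BL^{-60}$. Then (\ref{eq:sup}) gives
$$
\|\tilde f_u\|_{2,\eta+\eta'}^2\le8R\sqrt{2R\,\cE(u)}+120BT\qquad\mbox{for all }u .
$$
Take $s^2=400T$. By (\ref{eq:Young}) we get $s\|\tilde f_u\|_{2,\eta+\eta'}\le\delta\kappa\cE(u)+\delta Y$. Theorem \ref{th:dist} therefore yields
$$
\P\big(Z((1+\delta)\kappa)>Z'(\kappa)+\delta Y\big)\le3L^{-50}.
$$
The two variables are independent. By the first part, each of the events
$$
Z'(\kappa)\le(\alpha+\delta)Y,\qquad Z((1+\delta)\kappa)\ge(\alpha(1+\delta)^{-1/3}-\delta)Y
$$
has probability at least $1/2$. Consequently each of the events
$$
Z((1+\delta)\kappa)>(\alpha+2\delta)Y,\qquad Z(\kappa)<(\alpha(1+\delta)^{-1/3}-2\delta)Y
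$$
has probability at most $6L^{-50}$. Take the union over all $x,y$ and all integers $\kappa\in[T^{0.6},T]$. As $Z$ is monotone in $\kappa$, a small $\delta$ gives the lemma.
\end{proof}

\begin{theorem}\label{th:graph}
Let $0<\eps<\alpha$. Whp the following holds for all $x,y\in Q_0$ with $R\ge B^4$ and all $\kappa\in[T^{0.7},T^{0.8}]$.
\begin{enumerate}
\item[(a)] Every graph $v$ over $[x,y]$ with at most $3B$ edges and $\cE(v)\le R$ satisfies
$\omega(v)-\kappa\cE(v)\le(\alpha+\eps)Y$.
\item[(b)] Some graph $u$ over $[x,y]$ with $B$ edges and $\cE(u)\le CbR\kappa^{-4/3}$ satisfies
$\omega(u)-\kappa\cE(u)\ge(\alpha-\eps)Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
First let $x,y$ be lattice points as in Lemma \ref{le:Z}. Let $v$ have at most $3B$ edges and energy at most $2R$, and set $u_i=v(i\ell)$. Then $\cE(u)\le\cE(v)$. The function $w_v-f_u$ is bounded by $2$. Outside $O(B)$ segments it is the signed indicator of the region between $v$ and the staircase. This region consists of $O(B)$ triangles of total area at most $\ell\int|v'|$. Lemma \ref{le:basic}(i), the Cauchy--Schwarz inequality, (\ref{eq:sup}) and (\ref{eq:Young}) show that
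$$
\Big|\omega(v)-\int f_u\,d\omega\Big|\le CT^{1/2}R^{3/4}\cE(v)^{1/4}+CBT\le\delta\kappa\cE(v)+o(Y).
$$
So $\omega(v)-\kappa\cE(v)\le Z((1-\delta)\kappa)+o(Y)$, which gives (a).

For (b) choose $u$ nearly optimal for $Z((1+\delta)\kappa)$, with a nonnegative value. Then $\frac\kappa2\cE(u)\le Z(\kappa/2)\le CY$. This is the stated bound on the energy, and it is $o(R)$. Now apply the last display with $v=u$.

For general $x,y$, choose lattice points at distance at most one from them, and transport graphs by the direct similarity between the two chords. This multiplies $R$ and the energy by $1+O(1/R)$ and moves each vertex by at most $C$. For each edge $z$, the chord included, the winding number changes by the signed indicators of two triangles of area at most $C(1+|z|)$. By Lemma \ref{le:basic}(i), $\omega$ changes by at most $C(\sqrt{TBR}+BT)=o(Y)$.
\end{proof}

\section{The affine flow}\label{sec:flow}

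Let $\cC$ be either $\R^2$ or a closed sector of angle less than $\pi$. A {\it flow on} $\cC$ is a function $h_t(z)$, positively homogeneous of degree one in $z$ and smooth on $[t_0,t_1]\times(\cC\backslash\{0\})$, whose restriction to the unit circle satisfies $\varrho=h_t+h_t''>0$ and (\ref{eq:flow}). Each $h_t$ is convex, hence subadditive on $\cC$, and $h_t$ decreases in $t$. If all edge vectors $z$ of a path $\gamma$ lie in $\cC$, we call it a $\cC$-path and put $h_t(\gamma)=\sum_zh_t(z)$. We also fix a closed cone $\cC'$ with $\cC'\backslash\{0\}$ in the interior of $\cC$. For $\cC=\R^2$ we take $\cC'=\R^2$.

\begin{lemma}\label{le:step}
Let $h$ be a flow on $\cC$ and $0<\eps<\alpha$. Whp the following holds for all $t,t'\in[t_0,t_1]$ and $x,y\in Q_0$, where $e=y-x$.
\begin{enumerate}
\item[(a)] If $t'-t=(\alpha+\eps)b/T$, every $\cC$-path $\gamma\subset Q_0$ from $x$ to $y$ with at most $B$ edges satisfies
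$$\omega(\gamma)\le\Lambda\big(h_t(\gamma)-h_{t'}(e)\big)+B^5 .$$
\item[(b)] If $t'-t=(\alpha-\eps)b/T$ and $e\in\cC'$, there is a $\cC$-path $\gamma$ from $x$ to $y$ with at most $3B$ edges, $|\gamma|\le(1+Cb/T)|e|$, and
$$\omega(\gamma)\ge\Lambda\big(h_t(\gamma)-h_{t'}(e)\big)-B^5 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates in which $e=(R,0)$. If $e=0$, let the first axis be any direction in $\cC$. Let $G$ be $h_t$ minus its tangent linear function at $(1,0)$, so that $G(\gamma)=h_t(\gamma)-h_t(e)$. Let $\varrho$ be evaluated at time $t$ in this direction, and put $\kappa=\Lambda\varrho$. By compactness $c\le\varrho\le C$, and $h_t-c|\cdot|$ is convex on $\cC$. Hence $G(z)\ge c(|z|-z_1)$ and
\begin{equation}\label{eq:excess}
G(\gamma)\ge c(|\gamma|-R).
\end{equation}
The second derivative of $p\mapsto G(1,p)$ at $0$ is $\varrho$. So for graphs $v$ which are $\cC$-paths,
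\begin{equation}\label{eq:Taylor}
|\Lambda G(v)-\kappa\cE(v)|\le C\delta\kappa\cE(v)\qquad\mbox{if }|v'|\le2\delta .
\end{equation}
Finally, (\ref{eq:flow}) and $\Lambda/T=\Lambda^{-1/3}$ give, in the two cases,
\begin{equation}\label{eq:Euler}
\Lambda\big(h_t(e)-h_{t'}(e)\big)=(\alpha\pm\eps+o(1))\,bR\kappa^{-1/3}.
\end{equation}
We fix a small $\delta$, depending on $\eps$, $h$ and $\cC'$, and use Theorem \ref{th:graph} with $\delta$ in place of $\eps$.

(a) If $|\gamma|\ge(1+\delta^2)R$, then Lemma \ref{le:crude}, (\ref{eq:excess}) and $b=o(\Lambda)$ give $\omega(\gamma)\le\Lambda G(\gamma)+CBT$, which suffices. So let $|\gamma|<(1+\delta^2)R$. If $R<B^4$, Lemma \ref{le:crude} gives $\omega(\gamma)\le B^5$. Otherwise take the graph $v$ of Lemma \ref{le:flat}. It is a $\cC$-path with $G(v)\le G(\gamma)$, and by (\ref{eq:excess})
$$
\omega(\gamma)\le\omega(v)+\delta\Lambda G(\gamma)+CBT .
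$$
By (\ref{eq:Taylor}), $\kappa'\cE(v)\le(1-\delta)\Lambda G(\gamma)$ for $\kappa'=(1-C\delta)\kappa$ with a suitable $C$. Theorem \ref{th:graph}(a) for $\kappa'$ now gives
$$
\omega(\gamma)\le\Lambda G(\gamma)+(\alpha+C\delta)bR\kappa^{-1/3}+CBT,
$$
and (\ref{eq:Euler}) completes the proof of (a).

(b) If $R<B^4$, the single edge $e$ will do. Otherwise take $u$ from Theorem \ref{th:graph}(b) for $\kappa'=(1+C_1\delta)\kappa$, with $C_1$ a large constant. Its length exceeds $R$ by at most $\cE(u)\le CRb/T$. Apply Lemma \ref{le:flat} to $u$. The resulting graph $v$ is a $\cC$-path if $\delta$ is small. It is not longer than $u$, and $\cE(v)\le\cE(u)$ by Jensen's inequality. By Lemma \ref{le:flat}, (\ref{eq:Taylor}) and $b=o(\kappa)$,
$$
\omega(v)-\Lambda G(v)\ge\omega(u)-\kappa'\cE(u)-CBT\ge(\alpha-C\delta)bR\kappa^{-1/3}-CBT .
$$
By (\ref{eq:Euler}) we can take $\gamma=v$.
\end{proof}

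Iterating (a) from small to large scales, and (b) from large to small scales, gives the two estimates on which the main results rest.

\begin{theorem}\label{th:upper}
Let $h$ be a flow on $\cC$ with $t_1-t_0>\alpha$. Whp every $\cC$-path $\gamma\subset Q_0$ with $m\le L$ edges and chord $e$ satisfies
$$
\omega(\gamma)\le\Lambda\big(h_{t_0}(\gamma)-h_{t_1}(e)\big)+Cb|\gamma|+CmT .
$$
\end{theorem}

\begin{proof}
Choose $\eps$ with $\alpha+\eps<t_1-t_0$. Put $s_j=t_0+j(\alpha+\eps)b/T$ and $J=\lceil T/b\rceil$. Then $s_J\le t_1$ and $B^J\ge L$.

Divide the edges of $\gamma$ into consecutive groups of $B^6$, the last one possibly smaller, and let $\gamma_0$ be the path of chords. It has at most $1+mB^{-6}$ edges, and $h_{t_0}(\gamma_0)\le h_{t_0}(\gamma)$. By Lemma \ref{le:crude}, $\omega(\gamma)\le\omega(\gamma_0)+Cb|\gamma|+CmT$.

Obtain $\gamma_{j+1}$ from $\gamma_j$ in the same way, with groups of $B$ edges. Then $\gamma_J$ is the single edge $e$. By (\ref{eq:add}) and Lemma \ref{le:step}(a),
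$$
\omega(\gamma_j)-\omega(\gamma_{j+1})\le\Lambda\big(h_{s_j}(\gamma_j)-h_{s_{j+1}}(\gamma_{j+1})\big)+k_jB^5,
$$
where $k_j$ counts the groups with at least two edges. A group with one edge needs no error term, because $h_t$ decreases in $t$. Each of the counted groups lowers the number of edges, so $\sum k_j\le mB^{-6}$. Summation over $j$ proves the theorem.
\end{proof}

\begin{theorem}\label{th:lower}
Let $h$ be a flow on $\cC$ with $t_1-t_0<\alpha$. Whp, for all $x,y$ with $|x|,|y|\le2L$ and $e=y-x\in\cC'$, there is a $\cC$-path $\gamma$ from $x$ to $y$ with at most $L^{1-c}$ edges, $|\gamma|\le C|e|$, and
$$
\omega(\gamma)\ge\Lambda\Big(\sum_zh_{t(z)}(z)-h_{t_1}(e)\Big)-Cb|e|-L^{1-c}.
$$
Here the sum is over the edges of $\gamma$, $t(z)\in[t_0,t_1]$, and $t(z)=t_0$ whenever $z\in\cC'$.
\end{theorem}

\begin{proof}
Choose $\eps$ with $t_1-t_0<\alpha-\eps$. Put $s_j=t_0+j(\alpha-\eps)b/T$, and let $J$ be the largest index with $s_J\le t_1$. Start with the edge $e$, labelled $s_J$. Whenever an edge in $\cC'$ has a label $s_j$ with $j\ge1$, replace it by the path of Lemma \ref{le:step}(b) for $t=s_{j-1}$, $t'=s_j$, and label the new edges $s_{j-1}$. Let $\gamma$ be the final path and $t(z)$ its labels.

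The length never exceeds $(1+Cb/T)^J|e|\le C|e|$, so all vertices stay in $Q_0$. The number of edges and the number of replacements are at most
$$
(3B)^J\le L^{(t_1-t_0)/(\alpha-\eps)+o(1)} .
$$
Add up the inequalities of Lemma \ref{le:step}(b) using (\ref{eq:add}). Since $B^5=L^{o(1)}$ and $\Lambda|h_{s_J}(e)-h_{t_1}(e)|\le Cb|e|$, the claim follows.
\end{proof}

\section{Bottleneck matchings}\label{sec:bottle}

From now on we condition on $\eta_1(D_L)=\eta_2(D_L)=n$. The restrictions of $\eta_1,\eta_2$ to $D_L$ are then the two samples, magnified by $L$. The condition has probability at least $cL^{-2}$, so all previous statements remain true with conditional probability $1-O(n^{-4})$. This error is summable, and the normalized quantities in Theorems \ref{th:main} and \ref{th:upright} are $O(\sqrt n)$ deterministically. Bounds valid with this probability therefore give both almost sure convergence and convergence in mean.

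\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $0$ is an interior point of $D$. Every unit ball lies between $K'$ and $(1+\eps)K'$ for some smooth, positively curved unit ball $K'$. So we may also assume that $K$ is smooth and positively curved. Let $h_K$ be its support function, and put
$$
a=W_\infty(\mu_1|_{D_L},\mu_2|_{D_L}),\qquad r_*=(\alpha/\tau(K))^{3/4}.
$$
Then $a$ is distributed as $LW_n$ in the one-sample case and, by Birkhoff's theorem, as $LM_n$ in the two-sample case. Since $\Lambda=(\frac12\log n)^{3/4}$, we have to show that $a/\Lambda$ is close to $\sigma r_*$.

For $r>0$ let $h_t$ be the solution of (\ref{eq:flow}) with $h_0(z)=rh_K(z^\perp)$, where $z^\perp$ is $z$ turned by a right angle. Its lifetime is $r^{4/3}\tau(K)$, which equals $\alpha$ for $r=r_*$. By uniqueness $h_t$ is even. Hence it is positive and tends to $0$ at the end of its lifetime. We use $\cC=\cC'=\R^2$.

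\medskip\noindent{\it Lower bound.}
Let $r<r_*$ and $\eps>0$. Choose $t_1<\alpha$ with $h_{t_1}\le\eps h_0$, and put $t_0=0$. Apply Theorem \ref{th:lower} from $0$ to $e=(L/T,0)$ and from $e$ back to $0$. The two paths form a closed path $\Gamma$ with $m\le2L^{1-c}$ edges. It lies in $D_L$, since its length is $O(L/T)$. As $h_0(\Gamma)\ge2h_0(e)\ge cL/T$, we obtain
\begin{equation}\label{eq:witness}
\omega(\Gamma)\ge(1-2\eps)\Lambda h_0(\Gamma).
\end{equation}

We may assume $a\le T$. Take an optimal coupling of the two measures and a coupled pair $(p,p')$. The difference $w_\Gamma(p)-w_\Gamma(p')$ is at most the number of edges of $\Gamma$ which the segment from $p'$ to $p$ crosses from left to right, after the shift used to define $w_\Gamma$. If an edge $z$ is crossed in this way, then $p$ lies in a fixed closed rectangle on the right of that edge, with sides $|z|+Ca$ and $ah_K(z^\perp)/|z|$. By Lemma \ref{le:basic}(i) the rectangle has $\mu_1$-mass at most $(1+\eps)ah_K(z^\perp)+C_\eps T^2$. Integration with respect to the coupling gives
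$$
\sigma\omega(\Gamma)\le(1+\eps)\frac ar\,h_0(\Gamma)+C_\eps mT^2 .
$$
Since $mT^2=o(h_0(\Gamma))$, comparison with (\ref{eq:witness}) yields $a\ge(1-4\eps)\sigma r\Lambda$.

\medskip\noindent{\it Upper bound.}
Let $r>r_*$, so that the flow exists on $[0,t_1]$ for some $t_1>\alpha$. A path $\gamma\subset D_L$ with any number $m$ of edges can be cut into $\lceil m/L\rceil$ paths with at most $L$ edges each. The polygon of their chords is a fan of at most $m/L$ triangles, each contributing at most $CL\sqrt T$. As $h_{t_1}\ge0$, Theorem \ref{th:upper}, applied in both orientations, gives
\begin{equation}\label{eq:allm}
|\omega(\gamma)|\le\Lambda h_0(\gamma)+Cb|\gamma|+CmT .
\end{equation}

To remove the dependence on $m$ we smooth at scale $b$. Partition $D_L$ into the Voronoi cells of a maximal $b$-separated subset. The cells are convex, of diameter at most $2b$ and area at least $cb^2$. Let $\bar\mu_1,\bar\mu_2,\bar\omega$ be the measures on $D_L$ obtained by averaging over the cells. By Bernstein's inequality and $T=o(b^2)$, whp the densities of $\bar\mu_1,\bar\mu_2$ are $1+o(1)$ uniformly. We claim that every path $\gamma\subset D_L$ satisfies
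\begin{equation}\label{eq:smooth}
|\bar\omega(\gamma)|\le\Lambda h_0(\gamma)+Cb|\gamma| .
\end{equation}
A fan of triangles shows that $\int|w_\gamma|\,d\lambda\le|\gamma|^2$, which settles the case $|\gamma|\le b$. Otherwise cut $\gamma$ into $m\le2|\gamma|/b$ subpaths of length at most $b$, and let $\gamma'$ be the path of chords. By the same estimate $|\bar\omega(\gamma)-\bar\omega(\gamma')|\le Cb|\gamma|$. The oscillation of $w_{\gamma'}$ on a cell is at most the number of edges meeting it, the closing chord included. The cells meeting an edge $z$ have mass at most $Cb(|z|+b)$. Hence $|\bar\omega(\gamma')-\omega(\gamma')|\le Cb|\gamma|$. Now (\ref{eq:allm}) for $\gamma'$ proves (\ref{eq:smooth}).

Next let $S$ be a part of $D_L$ cut off by a chord of length $R$. Then
\begin{equation}\label{eq:cap}
|\bar\omega(S)|\le CbR .
\end{equation}
Indeed, $\bar\omega(D_L)=0$, so we may take the part of smaller area. By the relative isoperimetric inequality in $D$ this area is at most $CR^2$, which suffices for $R\le b$. For $R>b$ use Lemma \ref{le:basic}(i), and note that the cells meeting the chord have mass at most $CbR$.

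Let $f$ be continuous and piecewise linear. For almost every $s$, the set $\{f=s\}$ in the interior of $D_L$ consists of finitely many polygonal curves, which are closed or have both ends on $\partial D_L$. To a closed curve assign its winding number. To an arc assign its winding number plus or minus the indicator of a part cut off by its chord, with the sign that cancels the jump along the chord. With suitable orientations, the sum of these functions has the same jumps inside $D_L$ as $\I(f>s)$. So the two differ by a constant. Since $\bar\omega(D_L)=0$ and $b=o(\Lambda)$, the estimates (\ref{eq:smooth}), (\ref{eq:cap}) and the coarea formula give
\begin{equation}\label{eq:BV}
\Big|\int f\,d(\bar\mu_1-\bar\mu_2)\Big|\le(1+o(1))\,\sigma r\Lambda\int_{D_L}h_K(\nabla f)\,d\lambda ,
\end{equation}
uniformly in $f$. By approximation this holds for all Lipschitz functions.

Let $A\subset D_L$ be closed and nonempty, and let $d_A$ be the distance to $A$ in the given norm. Then $h_K(\nabla d_A)\le1$ almost everywhere. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $q=(1+\eps)\sigma r\Lambda$ and
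$$
\Phi(s)=\int\chi(d_A-sq)\,d\big((1-s)\bar\mu_1+s\bar\mu_2\big),\qquad0\le s\le1 .
$$
By (\ref{eq:BV}) and the bound on the densities,
$$
\Phi'(s)\ge\big((1-o(1))q-(1+o(1))\sigma r\Lambda\big)\int_{D_L}|\chi'(d_A-sq)|\,d\lambda\ge0 .
$$
Therefore $\bar\mu_1(A)\le\Phi(0)\le\Phi(1)\le\bar\mu_2(A+(q+1)K)$ for all $A$. By Strassen's form of the marriage theorem \cite{Str}, this means $W_\infty(\bar\mu_1,\bar\mu_2)\le q+1$. Averaging moved mass by at most $Cb$. Hence $a\le q+Cb\le(1+2\eps)\sigma r\Lambda$.

Letting $r\to r_*$ and $\eps\to0$ in both bounds proves the theorem.
\end{proof}

\section{Up-right matchings}\label{sec:upright}

For up-right matchings the unit ball is replaced by a quadrant, which evolves through hyperbolas. On the open positive quadrant put
\begin{equation}\label{eq:hyp}
h_t(z)=-g(t)\sqrt{z_1z_2},\qquad g(t)=\sqrt2\,(4t/3)^{3/4},\quad t>0 .
\end{equation}
On the unit circle $\varrho=\frac14g(t)(z_1z_2)^{-3/2}$. Since $g'=(4/g)^{1/3}$, equation (\ref{eq:flow}) holds. It also holds for $h_t(Mz)$ if $\det M=1$. Indeed, the Hessian of $h_t$ is $\varrho|z|^{-3}z^\perp\otimes z^\perp$, and $M^{\top}(Mz)^\perp=z^\perp$, so both sides of $\partial_th_t(z)=-|z|\varrho^{-1/3}$ transform in the same way.

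\begin{proof}[Proof of Theorem \ref{th:upright}]
We are in the two-sample case with $D_L=[0,L]^2$. By the defect form of Hall's theorem, $U_n$ is the largest excess of points of the first sample over points of the second in an increasing subset of the square. After a reflection,
$$
U_n=\sqrt2\,\max_S\omega(S),
$$
where $S$ runs through the closed regions below nondecreasing curves from $0$ to $e=(L,L)$. If the curve is a path $\gamma$ with $m$ edges, then $\I_S$ equals $w_\gamma$ plus the indicator of the triangle below the diagonal, except on $O(m)$ segments. By Lemma \ref{le:basic}(i),
\begin{equation}\label{eq:region}
|\omega(S)-\omega(\gamma)|\le C(L\sqrt T+mT).
\end{equation}
Since $\sqrt2\,g(\alpha)\Lambda=2(2\alpha/3)^{3/4}(\log n)^{3/4}$, we have to show that $\max_S\omega(S)/(\Lambda L)$ is close to $g(\alpha)$.

For the upper bound, cut a given curve into $m\le3L/b$ arcs of length at most $b$, and let $\gamma$ be the path of chords. The regions below the curve and below $\gamma$ differ only within $m$ rectangles of area at most $b^2$. These carry mass at most $CbL$. Let $M$ have positive entries and determinant one. Then $h_t(Mz)$, $\eps\le t\le\alpha+2\eps$, is a flow on the closed quadrant, and it is nonpositive. Theorem \ref{th:upper} and (\ref{eq:region}) give
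$$
\max_S\omega(S)\le-\Lambda h_{\alpha+2\eps}(Me)+CbL .
$$
Divide by $\Lambda L$, let $L\to\infty$, and then let $\eps\to0$ and $M$ tend to the identity.

For the lower bound, let $\cC'$ and $\cC$ be the sectors of the quadrant with slopes in $[\eps^2,\eps^{-2}]$ and $[\eps^3,\eps^{-3}]$. Apply Theorem \ref{th:lower} to the flow (\ref{eq:hyp}) with $t_0=\eps$ and $t_1=\alpha-\eps$. The resulting path $\gamma$ from $0$ to $e$ is increasing, so $\sum_z(z_1+z_2)=2L$. An edge in $\cC'$ has $t(z)=\eps$, and any other edge has $\sqrt{z_1z_2}\le\eps(z_1+z_2)$. Hence
$$
\omega(\gamma)\ge\Lambda L\big(g(\alpha-\eps)-2g(\eps)-2\eps g(\alpha)-o(1)\big).
$$
The path has at most $L^{1-c}$ edges. So (\ref{eq:region}) and $\eps\to0$ finish the proof.
\end{proof}

\section{The constant}

We close with some remarks on the limit in Theorem \ref{th:main}. It does not depend on $D$. Since the flow commutes with linear maps of determinant one, it does not change when such a map is applied to $K$.

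Along the flow the area $V$ decreases at a rate equal to the affine perimeter. By the affine isoperimetric inequality this rate is at most $(8\pi^2V)^{1/3}$. Integration gives $\tau(K)\ge\frac34(\lambda(K)/\pi)^{2/3}$, and thus
$$
\lim_{n\to\infty}\frac{\sqrt n\,W_n}{(\log n)^{3/4}}\le\Big(\frac{2\alpha}3\Big)^{3/4}\Big(\frac\pi{\lambda(K)}\Big)^{1/2},
$$
with equality for ellipses. Among all norms whose unit ball has a given area, the Euclidean norms therefore have the largest matching constant.

Ratios of the limits do not involve $\alpha$. For example, for the Euclidean norm on the unit square we get $U_n/(nM_n)\to\sqrt2$ almost surely. We know no closed expression for $\alpha$ itself, and our proof gives no rate of convergence.

\end{document}
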